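\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amscd,amsmath,amsthm}
\usepackage{hyperref}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\id{\operatorname{id}}
\def\rk{\operatorname{rk}}
\def\pr{\operatorname{pr}}
\def\Hom{\operatorname{Hom}}
\def\St{\operatorname{St}}
\def\Gr{\operatorname{Gr}}
\def\U{\mathrm U}
\def\SU{\mathrm{SU}}
\def\SO{\mathrm{SO}}
\def\Spin{\mathrm{Spin}}
\def\OO{\mathrm O}
\def\PL{\mathrm{PL}}
\def\Top{\mathrm{Top}}
\def\GG{\mathbf G}
\def\fru{\mathfrak u}
\def\K{\widetilde K}
\def\KO{\widetilde{KO}}
\def\abs#1{\left|#1\right|}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

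\begin{document}

\title{Smooth structures of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that homeomorphic quotients of compact Lie groups need not be
diffeomorphic, however highly connected they are.
The number of homogeneous smooth structures on one manifold
can grow exponentially with the dimension.
Moreover, every topologically trivial vector bundle of odd order
is induced from the stable tangent bundle of a homogeneous space
that is homeomorphic to a parallelisable one.
\end{abstract}
\maketitle

A quotient~$M=G/H$ of compact Lie groups comes with a distinguished
smooth structure.
The question whether the topology of~$M$ determines this structure
goes back to W.-C. and W.-Y.~Hsiang.
Kreck and Stolz found counterexamples of dimension seven
in~\cite{KS1}, \cite{KS2}.
They used secondary invariants that can be written in terms of
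$\eta$-invariants.
With a view to such classification problems,
Goette computed the $\eta$-invariants of compact homogeneous spaces
in~\cite{G}, see also~\cite{GKS}.

These methods apply to a rather special class of spaces.
The examples of Kreck and Stolz have~$\pi_2=\Z$.
They belong to infinite families obtained by varying the slope of a circle
in~$H$, and one finds homeomorphic members by solving congruences.
In contrast, each dimension contains only finitely many
$2$-connected homogeneous spaces~\cite{T},
and we know of no $2$-connected counterexample in the literature.
Also, the representation theoretic term in Goette's formula
is zero unless~$\rk G=\rk H+1$.
One might therefore hope that homeomorphic homogeneous spaces
are diffeomorphic once they are sufficiently highly connected.
Our main result shows that this is far from true.
In fact, the diffeomorphism classification within one homeomorphism type
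can be as complicated as the classification of graphs.

\begin{thm}[see Theorem~\ref{MainTheorem} below]
  For every~$k$ there is a constant~$C$ with the following property.
  If~$t\ge2$ and~$n\ge Ct^2$, then one can assign to each graph~$\Gamma$
  with vertices~$1$, \dots, $t$ a $k$-connected compact homogeneous
  space~$M_\Gamma$ of dimension~$n$, such that
  \begin{enumerate}
  \item all the spaces~$M_\Gamma$ are PL homeomorphic,
  \item $M_\Gamma$ and~$M_{\Gamma'}$ are diffeomorphic
    if and only if~$\Gamma$ and~$\Gamma'$ are isomorphic, and
  \item $M_\Gamma$ is parallelisable if~$\Gamma$ has no edges,
    and not even stably parallelisable otherwise.
  \end{enumerate}
\end{thm}

Thus the number of homogeneous smooth structures on one $k$-connected manifold
can grow exponentially with the dimension.

The spaces~$M_\Gamma$ are distinguished by their tangent bundles.
Milnor discovered in~\cite{Mi} that the tangent bundle of a manifold
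is not a topological invariant,
because there are nontrivial stable vector bundles
that are topologically trivial.
Our second result says that, away from the prime~$2$,
every instance of this phenomenon occurs among homogeneous spaces.

\begin{thm}[see Theorem~\ref{UnivTheorem} below]
  Let~$\delta$ be a topologically trivial stable vector bundle of odd order
  over a finite complex~$Y$.
  Then there are PL homeomorphic $2$-connected compact homogeneous
  spaces~$M_0$ and~$M_1$, such that~$M_0$ is parallelisable
  and~$\delta$ is induced from~$TM_1$ by a map~$Y\to M_1$.
\end{thm}

It follows that a characteristic class with coefficients in a
$\Z[\frac12]$-module is topologically invariant for homogeneous spaces
only if it is topologically invariant for all closed manifolds,
see Corollary~\ref{CharCor}.

The idea of the proofs is as follows.
If~$\delta$ is PL trivial, then the sphere bundle of a representative
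of large rank is PL homeomorphic to a product.
But sphere bundles of homogeneous vector bundles are rarely homogeneous.
We use instead the Stiefel bundle of all isometric embeddings
of a homogeneous complex vector bundle~$V$ into~$\C^N$,
which is always a homogeneous space.
The price is that its homotopy type depends on much more
than the spherical fibration of~$V$,
so we cannot compare it with a product.
We compare it with a second Stiefel bundle.
The key step is Theorem~\ref{AdamsTheorem}:
if~$V$ has finite order in $K$-theory,
then the Stiefel bundles of~$V$ and of~$\psi^aV$,
with~$a$ prime to this order,
become fibre homotopy equivalent after multiplication by some spheres.
This holds integrally, without any localisation.
Mazur's stable equivalence theorem then produces the homeomorphisms.

Several ingredients are classical.
We use the Galois symmetries from Sullivan's proof of the
Adams conjecture~\cite{Su};
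the related Frobenius maps of localised homogeneous spaces
were studied by Friedlander in~\cite{F}.
The idea of turning local equivalences into integral ones
by adding sphere factors is due to Hilton and Roitberg~\cite{HR}
and Zabrodsky~\cite{Z}.
Homogeneous spaces that are homotopy equivalent but not homeomorphic
have been found by Kamerich~\cite{Ka} and Ottenburger~\cite{O},
among others.

The article has two sections.
Section~\ref{StiefelKapitel} introduces Stiefel bundles,
collects the facts on PL trivial bundles that we need,
and treats Stiefel bundles over spheres as an example.
Section~\ref{AdamsKapitel} contains the fibre homotopy equivalence
and the proofs of the two theorems above.

\section{Stiefel bundles}\label{StiefelKapitel}

All complexes and manifolds are connected.
We write~$[V]$ for the class of a vector bundle in reduced $K$-theory.
Realification and complexification are denoted by~$r$ and~$c$,
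so~$rc=2$ and~$crv=v+\bar v$.

\subsection{Homogeneous Stiefel bundles}\label{HomogenAbschnitt}
By a {\em homogeneous space\/} we mean a quotient~$X=G/H$
of a compact connected Lie group by a closed subgroup.
We call~$v\in\K(X)$ {\em homogeneous\/} if~$v=[G\times_HV_0]$
for a unitary representation~$V_0$ of~$H$.
Each representation of~$H$ is a summand in the restriction
of a representation of~$G$, and the latter gives a trivial bundle.
Hence the homogeneous classes are just the reduced classes
in the image of the representation ring of~$H$.
In particular, they are closed under sums, negatives, products
and Adams operations.

Let~$V$ be a Hermitian vector bundle of rank~$n\ge1$ over a finite complex~$X$.
Let~$m\ge1$ and~$N=n+m$.
The {\em Stiefel bundle\/}
	$$\pi\colon\St_m(V)\to X$$
consists of all linear isometric embeddings~$e\colon V_x\to\C^N$.
The group~$\U(N)$ acts fibrewise on~$\St_m(V)$ by composition.
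The fibre~$F=\U(N)/\U(m)$ is $2m$-connected, and
\begin{equation}\label{FibreCohomology}
  H^*(F;\Z)=\Lambda(x_{m+1},\dots,x_N)\;,\qquad\deg x_l=2l-1\;.
\end{equation}
The projection~$\pr\colon\U(N)\to F$ is injective in cohomology,
and~$\pr^*x_l$ is the cohomology suspension of the universal
Chern class~$c_l$, see~\cite{B}.

Let~$\fru(V)$ be the bundle of skew-Hermitian endomorphisms of~$V$.
For~$v=[V]$, put
	$$Q(v)=[\fru(V)]-n\,rv\quad\in\KO(X)\;.$$
We have~$\fru(V\oplus V')=\fru(V)\oplus\fru(V')\oplus r(\bar V\otimes V')$.
This shows that~$Q(v)$ depends only on~$v$, that~$Q(0)=0$, and that
\begin{equation}\label{QFormel}
  Q(v+v')=Q(v)+Q(v')+r(\bar vv')\;.
\end{equation}
In particular, $Q(qv)=q\,Q(v)+\binom q2\,r(\bar vv)$,
so~$Q(v)$ has finite order if~$v$ has.

\begin{Lemma}\label{StiefelLemma}
  Let~$V\to X$ be as above, and let~$v=[V]$.
  \begin{enumerate}
  \item The class~$x_l$ is transgressive in~$\St_m(V)$,
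    and it transgresses to~$\pm c_l(-v)$.
  \item If~$X$ is a manifold, then
	$$[T\St_m(V)]=\pi^*\bigl([TX]+m\,rv-Q(v)\bigr)\;.$$
  \item If~$X=G/H$ and~$V$ is associated to~$\rho\colon H\to\U(n)$, then
	$$\St_m(V)=\bigl(G\times\U(N)\bigr)\big/\bigl(H\times\U(m)\bigr)\;,$$
    where the subgroup is embedded by~$(h,u)\mapsto(h,\rho(h)\oplus u)$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
Choose~$V^\perp$ with~$V\oplus V^\perp=X\times\C^{n'}$.
Then~$e\mapsto e\oplus\id$ maps~$\St_m(V)$ to the bundle
of orthonormal $n'$-frames in~$\C^N\oplus V^\perp$.
On fibres, this is the inclusion of~$F$ into~$\U(m+n')/\U(m)$,
which preserves the classes~$x_l$.
In the frame bundle, they transgress to the Chern classes of~$V^\perp$
up to sign~\cite{B}. This proves~(1).

Let~$W\to\St_m(V)$ be the bundle with fibre~$e(V_x)^\perp$ at~$e$,
so~$\pi^*V\oplus W$ is trivial of rank~$N$.
The vertical tangent bundle is~$r\Hom(\pi^*V,W)\oplus\pi^*\fru(V)$.
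Since~$r\Hom(V,V)\cong2\,\fru(V)$, its class is the pullback
of~$N\,rv-[\fru(V)]=m\,rv-Q(v)$. This proves~(2).

Finally, $G\times\U(N)$ acts transitively on~$\St_m(V)$,
and the subgroup in~(3) is the stabiliser of the standard embedding
over the base point.
\end{proof}

A {\em Stiefel product\/} over a homogeneous space~$X$ is a fibre product
	$$A=\St_{m_1}(V_1)\times_X\dots\times_X\St_{m_s}(V_s)$$
with homogeneous vector bundles~$V_i$.
Applying Lemma~\ref{StiefelLemma} repeatedly,
we see that~$A$ is again a homogeneous space, and that
\begin{equation}\label{TauFormel}
  [TA]=\pi^*\bigl([TX]+\tau(A)\bigr)\;,\qquad\text{where}\quad
  \tau(A)=\sum_i\bigl(m_i\,r[V_i]-Q([V_i])\bigr)\;.
\end{equation}
Homogeneous classes on~$X$ pull back to homogeneous classes on~$A$.
Since~$\St_m(X\times\C)=X\times S^{2m+1}$,
odd-dimensional spheres are allowed as factors.

Let~$v$ be a homogeneous class.
Choose homogeneous bundles~$V$ and~$V^\perp$ representing~$v$ and~$-v$,
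and put~$D_m(v)=\St_m(V)\times_X\St_m(V^\perp)$.
By~\eqref{QFormel},
\begin{equation}\label{DFormel}
  \tau\bigl(D_m(v)\bigr)=-Q(v)-Q(-v)=-r(\bar vv)\;.
\end{equation}

\subsection{PL trivial vector bundles}\label{PLAbschnitt}
Let~$\GG$ denote the monoid of stable self-equivalences of spheres,
and let~$Y$ be a finite complex.
A class in~$\KO(Y)$ is {\em PL trivial,} {\em topologically trivial\/}
or {\em fibre homotopy trivial\/} if its image in the group~$[Y,B\PL]$,
$[Y,B\Top]$ or~$[Y,B\GG]$ is zero, respectively.
By~\cite{KiS}, we have~$\Top/\PL=K(\Z/2,3)$,
and~$\Top/\OO$ has finite homotopy groups.
So topologically trivial classes have finite order,
and those of odd order are PL trivial.

The first lemma is a form of Mazur's theorem~\cite{Ma}.

\begin{Lemma}\label{MazurLemma}
  Let~$f\colon P_0\to P_1$ be a homotopy equivalence of closed
  simply connected smooth manifolds of dimension~$d\ge3$,
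  such that~$f^*[TP_1]-[TP_0]$ is PL trivial.
  Then~$P_0\times S^s$ and~$P_1\times S^s$ are PL homeomorphic
  for all~$s\ge d+2$.
\end{Lemma}

\begin{proof}
Deform~$f$ into a smooth embedding of~$P_0$ in the interior
of~$P_1\times D^{s+1}$.
Its normal bundle~$\nu$ represents~$f^*[TP_1]-[TP_0]$.
The complement of an open tubular neighbourhood is a simply connected
$h$-cobordism, so~$P_1\times S^s$ is diffeomorphic to the sphere bundle
of~$\nu$.
The rank of~$\nu$ lies in the stable range~\cite{HW},
so~$\nu$ is trivial as a PL microbundle.
By uniqueness of regular neighbourhoods,
its disc bundle is PL homeomorphic to~$P_0\times D^{s+1}$.
Now pass to the boundaries.
\end{proof}

Let~$j\ge2$.
We need three facts, for which we refer to~\cite{KM}, \cite{A}
and~\cite{MM}, Chapters~2, 4 and~5.
First, the cokernel of~$\pi_{4j}(\GG/\OO)\to\pi_{4j}(\GG/\PL)=\Z$
is the group~$bP_{4j}$.
The odd part of its order is~$2^{2j-1}-1$ times the numerator
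of~$\abs{B_{2j}}/4j$.
Second, let~$J_j$ be the order of the image
of~$\pi_{4j}(B\OO)\to\pi_{4j}(B\GG)$.
Its odd part is that of the denominator of~$B_{2j}/4j$,
so an odd prime~$p$ divides~$J_j$ if and only if~$p-1$ divides~$2j$.
Third, Sullivan's theorem gives a homotopy equivalence
\begin{equation}\label{SullivanEq}
  \GG/\PL\bigl[\tfrac12\bigr]\simeq B\SO\bigl[\tfrac12\bigr]\;.
\end{equation}
If~$p-1$ divides~$2j$, then~$p$ divides neither the numerator
of~$B_{2j}/4j$ nor~$2^{2j-1}-1$. So for odd primes~$p$,
\begin{equation}\label{PrimeFormel}
  p\mid\abs{bP_{4j}}\qquad\Longrightarrow\qquad
  (p-1)\nmid2j\quad\text{and}\quad p\nmid J_j\;.
\end{equation}
The next lemma extends Milnor's example in~\cite{Mi},
where~$Y$ is a Moore space.

\begin{Lemma}\label{MilnorLemma}
  Let~$\omega$ generate~$\KO(S^{4j})$,
  and let~$g\colon Y\to S^{4j}$ be a map from a finite complex
  such that~$g^*\omega$ has finite order.
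  Let~$\delta$ be a multiple of~$g^*\omega$
  whose order~$q$ is odd and divides~$\abs{bP_{4j}}$.
  Then~$\delta$ is PL trivial.
\end{Lemma}

\begin{proof}
Let~$e$ be the order of~$g^*\omega$.
By~\eqref{PrimeFormel}, the class~$\delta'=\frac eq\,J_j\,g^*\omega$
has order~$q$, so~$\delta$ is a multiple of it.
Lift~$J_j\,\omega$ to~$\pi_{4j}(\GG/\OO)$.
The image of this lift in~$\pi_{4j}(\GG/\PL)$ has the form~$qy$.
Hence the image of~$\delta'$ in~$[Y,B\PL]$ comes
from~$g^*(ey)\in[Y,\GG/\PL]$.

Under~\eqref{SullivanEq}, the element~$ey$ corresponds to
a $\Z[\frac12]$-multiple of~$e\omega$,
whose composition with~$g$ is null-homotopic.
So the order of~$g^*(ey)$ with respect to Whitney sum is a power of~$2$.
Since~$\delta'$ has odd order, its image in~$[Y,B\PL]$ vanishes.
\end{proof}

Sullivan's splitting of~$\GG/\OO$ describes all PL trivial classes
of odd order. We state it in the form that we will use.

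\begin{Proposition}\label{ThetaProp}
  Let~$p$ be an odd prime, and let~$a>1$ generate~$(\Z/p^2)^\times$.
  There is a natural map~$\theta\colon\KO(Y)_{(p)}\to\KO(Y)_{(p)}$,
  defined for all finite complexes~$Y$, with the following properties.
  \begin{enumerate}
  \item If~$x$ has $p$-power order and~$\theta(x)=0$,
    then~$\psi^ax-x$ is PL trivial.
  \item If~$\delta$ has $p$-power order and is fibre homotopy trivial,
    then~$\delta=\psi^ax-x$ for some~$x$ of $p$-power order.
    If~$\delta$ is PL trivial, one can choose~$x$ with~$\theta(x)=0$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
Localise all spaces at~$p$.
By the Adams conjecture, $\psi^a-1$ lifts to a
map~$\alpha\colon B\SO\to\GG/\OO$.
There is a map~$\iota\colon\operatorname{Cok}J\to\GG/\OO$,
such that the Whitney sum~$\alpha+\iota\colon
B\SO\times\operatorname{Cok}J\to\GG/\OO$ is a homotopy equivalence.
Moreover, $\operatorname{Cok}J$ has the $K$-theory of a point~\cite{HS},
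and each map~$\operatorname{Cok}J\to B\SO$ is null-homotopic
on finite complexes.
See~\cite{MM}, Chapter~5, for these statements.
Let~$\theta$ be the composition
of~$\alpha$ with~$\GG/\OO\to\GG/\PL\simeq B\SO$.

If~$\theta(x)=0$, then~$\alpha(x)$ maps to zero in~$[Y,\GG/\PL]$,
so~$\psi^ax-x$ maps to zero in~$[Y,B\PL]$. This proves~(1).

In~(2), the class~$\delta$ has a lift~$z=\alpha(x)+\iota(z')$ to~$\GG/\OO$.
The maps from~$\GG/\OO$ to~$B\SO$ and to~$\GG/\PL$ respect Whitney sums
and annihilate~$\iota(z')$.
So~$\delta=\psi^ax-x$.
Because~$\psi^a-1$ is injective on~$\KO(Y)\otimes\Q$,
the class~$x$ is torsion.
If~$\delta$ is PL trivial, choose~$z$ to come from~$\PL/\OO$.
Then it maps to zero in~$[Y,\GG/\PL]$, so~$\theta(x)=0$.
\end{proof}

\subsection{Stiefel bundles over spheres}\label{SphereAbschnitt}
We construct highly connected homogeneous spaces
that carry homogeneous classes of finite order.
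Write~$S^{4j}=\Spin(4j+1)/\Spin(4j)$ with~$j\ge2$.
The two half spinor bundles represent~$\pm\beta$,
where~$\beta$ generates~$\K(S^{4j})$.
Recall that~$\bar\beta=\beta$, that~$\psi^a\beta=a^{2j}\beta$, and that
\begin{equation}\label{BottFormel}
  c_{2j}(i\beta)=i\,(2j-1)!\,u_0\qquad\text{for all~$i\in\Z$,}
\end{equation}
where~$u_0$ is a generator of~$H^{4j}(S^{4j};\Z)$.
For~$q\ge1$, consider
	$$g\colon X_{j,q}=D_{2j-1}(q\beta)\to S^{4j}\;.$$
If we use~$q$ copies of each half spinor bundle
and put~$N=2^{2j-1}q+2j-1$, then
	$$X_{j,q}=\frac{\Spin(4j+1)\times\U(N)\times\U(N)}
		{\Spin(4j)\times\U(2j-1)\times\U(2j-1)}\;.$$

\begin{Proposition}\label{SphereProp}
  The homogeneous space~$X_{j,q}$ is $(4j-2)$-connected
  and stably parallelisable.
  The order of~$g^*\beta$ is a multiple of~$q$ and divides~$q\,(2j-1)!$.
  If a prime~$p$ divides~$q$,
  then~$H^{4j}(X_{j,q};\F_p)$ is one-dimensional and spanned by~$g^*u_0$.
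\end{Proposition}

\begin{proof}
The fibre of~$g$ is $(4j-2)$-connected.
Products in~$\K(S^{4j})$ vanish,
so~$[TX_{j,q}]=0$ by~\eqref{TauFormel} and~\eqref{DFormel}.

The fibre has cohomology~$\Z^2$ in degree~$4j-1$, and none in degree~$4j$.
By Lemma~\ref{StiefelLemma}~(1) and~\eqref{BottFormel},
both generators transgress to~$\pm q\,(2j-1)!\,u_0$.
The Wang sequence now gives the last claim,
and it shows that the integral class~$g^*u_0$ has order~$q\,(2j-1)!$.
By~\eqref{BottFormel}, $i\,g^*\beta=0$ implies that~$q$ divides~$i$.

The class~$-q\,g^*\beta$ is represented by the bundle~$W$ of rank~$2j-1$
from the proof of Lemma~\ref{StiefelLemma}.
So it is annihilated by the operation~$\gamma^{2j}$.
On~$\K(S^{4j})$, the Chern character of~$\gamma^{2j}$ is~$c_{2j}$,
so~$\gamma^{2j}$ is multiplication by~$\pm(2j-1)!$.
Hence~$q\,(2j-1)!\,g^*\beta=0$.
\end{proof}

\section{An Adams conjecture for Stiefel bundles}\label{AdamsKapitel}

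We show that an Adams operation on a class of finite order
changes its Stiefel bundle only in a way that sphere factors can absorb.
This allows us to alter the tangent bundle of a homogeneous space
within its homotopy type.

\subsection{A fibre homotopy equivalence}\label{EquivAbschnitt}
Fix~$N$ and a prime~$b>N$.
For~$n\le N$, Sullivan constructs in~\cite{Su}, Section~5,
an {\em unstable Adams operation\/}
	$$\psi_n\colon B\U(n)\to B\U(n)\;,$$
which multiplies~$H^{2l}$ by~$b^l$.
If a bundle~$V$ of rank~$n$ over a finite complex is classified by~$\kappa$,
let~$\Psi V$ be the bundle classified by~$\psi_n\circ\kappa$.
We will use that
\begin{equation}\label{PsiFormel}
  [\Psi V]=\psi^b[V]\qquad\text{and}\qquad
  \Psi(V\oplus W)\cong\Psi V\oplus\Psi W
\end{equation}
if~$\rk V+\rk W\le N$.
The first equation can be checked on Grassmannians with the Chern character.
The second one follows from the construction of~$\psi_n$,
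which glues self-maps of the $p$-completions of~$B\U(n)$.
For~$p\ne b$, one takes the action of an element
of~$\operatorname{Gal}(\bar\Q/\Q)$ that multiplies~$H^2$ by~$b$.
We use the same element for all~$n$.
It commutes with the Whitney sum maps, because these are defined over~$\Q$.
For~$p=b$, one replaces~$\U(n)$ by~$\U(1)^n\rtimes\Sigma_n$
and takes the $b$-th power on the torus,
which also commutes with block sums.
Thus the classifying maps of the two bundles in~\eqref{PsiFormel} agree
after completion at each prime.
Over a finite complex, they are then homotopic
by the Hasse principle of~\cite{Su}, Section~3.

\begin{Proposition}\label{MapProp}
  Let~$V$ be a Hermitian bundle of rank~$n$ over a finite complex~$X$,
  and let~$b>N=n+m$ be prime.
  There is a map~$f\colon\St_m(V)\to\St_m(\Psi V)$ over~$X$
  whose restriction to a fibre satisfies~$f^*x_l=b^l\,x_l$
  for~$m<l\le N$.
\end{Proposition}

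\begin{proof}
Write~$P=\St_m(V)$ and~$P'=\St_m(\Psi V)$.
Let~$Z=\Gr_m(\C^s)\subset B\U(m)$ with~$2(s-m)\ge\dim P$,
and let~$E$ denote the tautological bundle.
By~\eqref{PsiFormel}, the square
$$\begin{CD}
	X\times Z@>V\oplus E>>B\U(N)\\
	@V\id\times\psi_mVV@VV\psi_NV\\
	X\times B\U(m)@>\Psi V\oplus E>>B\U(N)
\end{CD}$$
commutes up to homotopy.
The homotopy fibre of the upper map is the bundle~$R\to X\times Z$
of isometries~$V_x\oplus E_z\to\C^N$.
Similarly, the lower map gives~$R'\to X\times B\U(m)$.
A choice of homotopy yields a map~$h\colon R\to R'$
covering~$\id\times\psi_m$.
On a fibre~$\U(N)\simeq\Omega B\U(N)$, it is homotopic to~$\Omega\psi_N$,
which multiplies the suspension of~$c_l$ by~$b^l$.

Restricting isometries to the first summand gives
maps~$\rho\colon R\to P$ and~$\rho'\colon R'\to P'$ over~$X$.
The fibre of~$\rho$ is the space of isometric embeddings~$\C^m\to\C^s$,
which is $2(s-m)$-connected.
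So~$\rho$ has a section~$\sigma$, and we put~$f=\rho'\circ h\circ\sigma$.

Now restrict to a point~$x\in X$,
and let~$i\colon\U(N)\to R_x$ be the inclusion of a fibre of~$R_x\to Z$,
so~$\rho\circ i=\pr$.
The map~$\rho^*\colon H^*(F)\to H^*(R_x)$ is bijective
in degrees up to~$\dim F$, with inverse~$\sigma^*$.
Therefore~$\pr^*\sigma^*=i^*$ in these degrees, and
	$$\pr^*f^*x_l=i^*h^*\rho^{\prime*}x_l
	=(\Omega\psi_N)^*\pr^*x_l=b^l\,\pr^*x_l\;.$$
The claim follows because~$\pr^*$ is injective.
\end{proof}

For classes of finite order, the restriction to large primes~$b$
does no harm. This is a case of Adams' periodicity theorem~\cite{A}.

\begin{Lemma}\label{PeriodLemma}
  Let~$X$ be a finite complex, let~$v\in\K(X)$ satisfy~$qv=0$,
  and let~$a\ge1$ be prime to~$q$.
  Then~$\psi^bv=\psi^av$ for infinitely many primes~$b$.
\end{Lemma}

\begin{proof}
By the splitting principle, we may assume that~$v=\sum_\nu y_\nu$,
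where each~$1+y_\nu$ is a line bundle.
Then~$\psi^bv=\sum_{i\ge1}\binom bi\,s_i$ with~$s_i=\sum_\nu y_\nu^i$,
and only finitely many~$s_i$ are nonzero.
The~$s_i$ are iterated differences of the sequence~$\psi^bv$,
so~$qs_i=0$.
Each function~$b\mapsto\binom bi\bmod q$ has a power of~$q$ as a period.
Hence~$\psi^bv$ depends only on~$b$ modulo a power of~$q$,
and Dirichlet's theorem applies.
\end{proof}

\begin{Theorem}\label{AdamsTheorem}
  Let~$X$ be a finite complex, let~$v\in\K(X)$ have finite order,
  and let~$a\ge1$ be prime to this order.
  Let~$V$ and~$V'$ be Hermitian bundles of the same rank~$n\ge\frac12\dim X$
  with~$[V]=v$ and~$[V']=\psi^av$.
  For~$m\ge1$, put
	$$S=S^{2m+1}\times S^{2m+3}\times\dots\times S^{2(n+m)-1}\;.$$
  Then~$\St_m(V)\times S$ and~$\St_m(V')\times S$
  are fibre homotopy equivalent over~$X$.
\end{Theorem}

\begin{proof}
Write~$P=\St_m(V)$, $P'=\St_m(V')$ and~$N=n+m$,
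and fix a fibre~$F\subset P$.
For~$m<l\le N$, let~$z_l$ generate~$H^{2l-1}(S^{2l-1})$.
We begin with three kinds of auxiliary maps.

The class~$c_l(-v)$ is torsion.
So by Lemma~\ref{StiefelLemma}~(1),
a nonzero multiple of~$x_l$ extends to~$P$.
On a finite complex, each cohomology class of odd degree
has a nonzero multiple that is induced by a map to a sphere~\cite{Se}.
Hence there are maps
	$$u_l\colon P\to S^{2l-1}\qquad\text{with}\qquad
	u_l^*z_l|_F=t_l\,x_l\quad\text{and}\quad t_l>0\;.$$
Next, a generator of~$\pi_{2l-1}(\U(N))$ gives a map
	$$w_l\colon S^{2l-1}\to\U(N)\qquad\text{with}\qquad
	w_l^*\pr^*x_l=(l-1)!\,z_l\;.$$
Finally, on an odd-dimensional sphere,
the map~$(y,y')\mapsto y-2\langle y,y'\rangle\,y'$ has degree~$-1$ in~$y$
and degree~$\pm2$ in~$y'$.
So there are maps~$S^{2l-1}\times S^{2l-1}\to S^{2l-1}$
of bidegree~$(d,2)$ for all~$d\in\Z$.

We now choose the prime.
By Lemma~\ref{PeriodLemma}, there is a prime~$b$ with~$\psi^bv=\psi^av$
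that exceeds~$N$ and all~$t_l$.
The bundles~$\Psi V$ and~$V'$ are stably isomorphic by~\eqref{PsiFormel},
and hence isomorphic because~$2n\ge\dim X$.
So Proposition~\ref{MapProp} provides a map~$f\colon P\to P'$.
Choose integers~$d_l$ and~$k_l$ with
\begin{equation}\label{BezoutFormel}
  b^l\,d_l-2t_l\,(l-1)!\,k_l=1\;,
\end{equation}
and maps~$\mu_l$ of bidegree~$(d_l,2)$.
Define~$\Phi\colon P\times S\to P'\times S$ by
	$$\Phi\bigl(e,(y_l)_l\bigr)
	=\Bigl(w_{m+1}(y_{m+1})^{k_{m+1}}\cdots w_N(y_N)^{k_N}\circ f(e)\,,\;
		\bigl(\mu_l(y_l,u_l(e))\bigr)_l\Bigr)\;.$$
This is a map over~$X$.

The cohomology of the fibre~$F\times S$ is the exterior algebra
on the classes~$x_l$ and~$z_l$.
Its module of indecomposables has the basis~$x_l$, $z_l$ in degree~$2l-1$.
Restricting~$\Phi$ to the factors~$F$ and~$S^{2l-1}$ of~$F\times S$,
we find that
	$$\Phi^*x_l\equiv b^l\,x_l+(l-1)!\,k_l\,z_l
		\qquad\text{and}\qquad
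	\Phi^*z_l\equiv2t_l\,x_l+d_l\,z_l$$
modulo decomposables.
By~\eqref{BezoutFormel}, $\Phi^*$ is bijective on indecomposables.
It is therefore surjective on~$H^*(F\times S;\Z)$, and hence bijective.
Since~$F\times S$ is simply connected,
$\Phi$ is a homotopy equivalence on fibres.
By Dold's theorem~\cite{D}, it is a fibre homotopy equivalence.
\end{proof}

\subsection{Changing the tangent bundle}\label{TangentAbschnitt}
We apply Theorem~\ref{AdamsTheorem} twice,
so that the quadratic terms in~\eqref{TauFormel} cancel.

\begin{Proposition}\label{ChangeProp}
  Let~$v$ be a homogeneous class of finite order on a homogeneous space~$X$,
  let~$a\ge1$ be prime to this order, and let~$k\ge1$.
  There are fibre homotopy equivalent Stiefel products~$A_0$, $A_1\to X$
  with $k$-connected fibres, such that
	$$\tau(A_0)=0\qquad\text{and}\qquad\tau(A_1)=r(\psi^av-v)\;.$$
  Both bundles have a section,
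  and both have an odd-dimensional sphere as a factor.
\end{Proposition}

\begin{proof}
Represent~$v$ and~$v'=\psi^av$ by homogeneous bundles~$V$ and~$V'$.
Adding trivial bundles, we may assume that both have
rank~$n\ge\frac12\dim X$.
Choose~$m$ with~$2m\ge\max(k,\dim X)$.
By Theorem~\ref{AdamsTheorem} for~$m+1$ and for~$m$,
there is a product~$S$ of odd-dimensional spheres
of dimension at least~$2m+1$, such that
\begin{align*}
  B_0&=\St_{m+1}(V)\times_X\St_m(V')\times S\\
  \text{and}\qquad
  B_1&=\St_{m+1}(V')\times_X\St_m(V)\times S
\end{align*}
are fibre homotopy equivalent.
By~\eqref{TauFormel},
	$$\tau(B_0)=(m+1)\,rv+m\,rv'-Q(v)-Q(v')
		\quad\text{and}\quad
	\tau(B_1)=\tau(B_0)+r(v'-v)\;.$$
The class~$\tau(B_0)$ has some finite order~$e$.
Let~$A_0$ be the fibre product of~$e$ copies of~$B_0$,
and obtain~$A_1$ by replacing one of these copies with~$B_1$.
The fibres are $2m$-connected, so sections exist.
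\end{proof}

Recall that the product of an odd-dimensional sphere
with a stably parallelisable manifold of positive dimension is parallelisable.
All examples below have such a sphere factor,
so they are parallelisable as soon as their stable tangent bundle is trivial.

\subsection{Universality}\label{UnivAbschnitt}
To realise a given bundle over a finite complex,
we impose the conditions of Proposition~\ref{ThetaProp}
on the tautological bundle of a Grassmannian.
This can be done without leaving the class of homogeneous spaces.

\begin{Theorem}\label{UnivTheorem}
  Let~$Y$ be a finite complex, and let~$\delta\in\KO(Y)$
  be fibre homotopy trivial and of odd order.
  Then there are homotopy equivalent $2$-connected homogeneous
  spaces~$M_0$ and~$M_1$ and a map~$h\colon Y\to M_1$,
  such that~$M_0$ is parallelisable and~$h^*[TM_1]=\delta$.
  If~$\delta$ is topologically trivial,
  then~$M_0$ and~$M_1$ can be chosen PL homeomorphic.
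\end{Theorem}

\begin{proof}
The primary components of~$\delta$ are multiples of~$\delta$,
so they satisfy the same hypotheses.
By taking products, we may thus assume that the order of~$\delta$
is a power of an odd prime~$p$.
We first treat the case that~$\delta$ is topologically trivial,
and hence PL trivial.

By Proposition~\ref{ThetaProp}~(2), we have~$\delta=\psi^ax-x$
with~$\theta(x)=0$ and~$qx=0$, where~$q>1$ is a power of~$p$.
Put~$w=\frac{q+1}2\,cx$.
Then~$rw=x$, $qw=0$ and~$\bar w=w$, so in particular~$c_1(w)=0$.
Fix~$n\ge\max(2,\dim Y)$, let~$\Gr=\Gr_n(\C^{2n})$,
and let~$u$ be the class of the tautological bundle.
There is a map~$\kappa\colon Y\to\Gr$ with~$\kappa^*u=w$.
Since~$c_1(w)=0$, it lifts to the circle bundle
	$$B=\SU(2n)\big/\bigl(\SU(n)\times\SU(n)\bigr)\to\Gr\;.$$

The class~$c\,\theta(ru)\in\K(\Gr)_{(p)}$ pulls back
to~$c\,\theta(x)=0$ on~$Y$.
Multiplying it by a suitable integer prime to~$p$,
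we get an integral class~$\rho\in\K(\Gr)$ with~$\kappa^*\rho=0$ in~$\K(Y)$.
The ring~$K(\Gr)$ is generated by the exterior powers
of the tautological bundle.
So the pullbacks of~$\rho$ and~$qu$ to~$B$ are given by
representations of~$\SU(n)\times\SU(n)$,
of dimensions~$N_1$, $N_2\ge n$, say.
These representations are special unitary, and we let
	$$X'=\frac{\SU(2n)\times\SU(N_1)\times\SU(N_2)}{\SU(n)\times\SU(n)}
	\to B$$
be the associated principal $\SU(N_1)\times\SU(N_2)$-bundle.
This is a $2$-connected homogeneous space.
Both vector bundles become trivial over~$Y$.
After rescaling one basis vector,
the trivialisations are special unitary.
So~$\kappa$ lifts to~$X'$.

Let~$v\in\K(X')$ be the pullback of~$u$.
It is homogeneous, and by construction~$qv=0$ and~$c\,\theta(rv)=0$.
Because~$p$ is odd, we conclude that~$\theta(rv)=0$.
The complex tangent bundle of~$\Gr$ is~$(n+\bar u)(n-u)$ in $K$-theory,
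and principal bundles have trivial vertical tangent bundles. Hence
	$$[TX']=-r(\bar vv)\;.$$
Let~$X$ be the fibre product over~$X'$ of~$q-1$ copies of~$D_n(v)$.
It is $2$-connected, and by~\eqref{DFormel},
$[TX]$ is the pullback of~$-q\,r(\bar vv)=0$.
The fibre of~$X\to X'$ is $2n$-connected,
so~$\kappa$ lifts to a map~$\kappa'\colon Y\to X$.

Denote the pullback of~$v$ to~$X$ again by~$v$, and put
	$$\delta_X=r(\psi^av-v)=\psi^a(rv)-rv\;.$$
Then~$\kappa^{\prime*}\delta_X=\delta$,
and~$\delta_X$ is PL trivial by Proposition~\ref{ThetaProp}~(1).
Proposition~\ref{ChangeProp} with~$k=2$ gives
fibre homotopy equivalent homogeneous spaces~$A_0$ and~$A_1$ over~$X$,
with~$[TA_0]=0$ and~$[TA_1]=\pi^*\delta_X$.
By Lemma~\ref{MazurLemma}, the spaces~$M_i=A_i\times S^s$
are PL homeomorphic for large~$s$.
We obtain~$h$ by composing~$\kappa'$ with a section of~$M_1\to X$.

If~$\delta$ is only fibre homotopy trivial,
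we use the same construction with~$\rho=0$ and put~$M_i=A_i$.
\end{proof}

\begin{Corollary}\label{CharCor}
  Let~$\Lambda$ be a $\Z[\frac12]$-module,
  and let~$\chi\in H^*(B\OO;\Lambda)$.
  Assume that~$f^*\chi(TM')=\chi(TM)$ for all PL
  homeomorphisms~$f\colon M\to M'$ of simply connected homogeneous spaces.
  Then the same holds for all homeomorphisms of closed smooth manifolds.
\end{Corollary}

\begin{proof}
We first show that each orientable class~$\zeta\in\KO(Y)$
over a finite complex is induced from the tangent bundle
of a simply connected homogeneous space.
Let~$n>\dim Y+2$, and let~$L=\SO(2n)/(\SO(n-1)\times\SO(n))$.
This is the sphere bundle of the tautological bundle
over the Grassmannian of oriented $n$-planes in~$\R^{2n}$.
If~$y$ is the class of the tautological bundle, then~$[TL]=y-y^2$.
Because~$\KO(Y)$ is nilpotent,
we can solve the equation~$y'=\zeta+y^{\prime2}$ in~$\KO(Y)$ by iteration.
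The solution is orientable, so by our choice of~$n$,
it is induced from~$y$ by a map~$\lambda\colon Y\to L$.
Then~$\lambda^*[TL]=\zeta$.

Now let~$\varphi\colon Y\to Y'$ be a homeomorphism of closed smooth manifolds.
The class~$\varphi^*[TY']-[TY]$ is topologically trivial,
so it has finite order.
Let~$\delta$ be its component of odd order,
and let~$\zeta=[TY]-[\det TY]$.
The class~$\chi$ does not distinguish between stable bundles
that differ by a class of $2$-power order.
Hence~$\chi(TY)=\chi(\zeta)$ and~$\varphi^*\chi(TY')=\chi(\zeta+\delta)$.
Take~$M_0$, $M_1$ and~$h$ from Theorem~\ref{UnivTheorem},
and let~$f\colon M_1\to M_0$ be a PL homeomorphism.
We apply the assumption to~$f\times\id_L$ and pull back by~$(h,\lambda)$.
This gives~$\chi(\zeta)=\chi(\zeta+\delta)$.
\end{proof}

\subsection{Highly connected homogeneous spaces}\label{MainAbschnitt}
We now apply Proposition~\ref{ChangeProp} to the spaces of
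section~\ref{SphereAbschnitt}.
In the simplest examples, the smooth structure is detected
by the order of the tangent bundle.

\begin{Theorem}\label{OrderTheorem}
  Let~$j\ge2$.
  There are PL homeomorphic $(4j-2)$-connected homogeneous spaces~$M_d$,
  one for each odd divisor~$d$ of~$\abs{bP_{4j}}$,
  such that~$[TM_d]$ has order~$d$ and~$M_1$ is parallelisable.
\end{Theorem}

\begin{proof}
Let~$q$ be the odd part of~$\abs{bP_{4j}}$, and let~$X=X_{j,q}$.
By Proposition~\ref{SphereProp}, some multiple~$v$ of~$g^*\beta$ has order~$q$.
Since~$crv=2v$, the class~$rv$ has order~$q$ as well.
Let~$a$ be a primitive root modulo each prime factor of~$q$.
By~\eqref{PrimeFormel}, $a^{2j}-1$ is prime to~$q$, so
	$$\delta=r(\psi^av-v)=(a^{2j}-1)\,rv$$
has order~$q$.
It is a multiple of~$g^*\omega$,
which has finite order because~$2\omega=rc\,\omega$ is a multiple of~$r\beta$.
By Lemma~\ref{MilnorLemma}, $\delta$ is PL trivial.

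Take~$A_0$ and~$A_1$ from Proposition~\ref{ChangeProp} with~$k=4j$.
Let~$P_d\to X$ be the fibre product of~$q/d$ copies of~$A_1$
and~$q-q/d$ copies of~$A_0$.
These spaces are fibre homotopy equivalent,
and~$[TP_d]$ is the pullback of~$\frac qd\,\delta$.
This class has order~$d$ because~$P_d\to X$ has a section.
By Lemma~\ref{MazurLemma}, we can take~$M_d=P_d\times S^s$ with~$s$ large.
\end{proof}

For example, $j=2$ and~$d=7$ give a pair of $6$-connected homogeneous spaces
that are homeomorphic, although only one of them is parallelisable.
For our main result, we work over a power of~$X_{j,p}$.
Graphs have no loops or multiple edges.

\begin{Theorem}\label{MainTheorem}
  For every~$k$ there is a constant~$C$ with the following property.
  If~$t\ge2$ and~$n\ge Ct^2$, then there are $k$-connected homogeneous
  spaces~$M_\Gamma$ of dimension~$n$,
  one for each graph~$\Gamma$ with vertices~$1$, \dots, $t$, such that
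  \begin{enumerate}
  \item all the spaces~$M_\Gamma$ are PL homeomorphic,
  \item $M_\Gamma$ and~$M_{\Gamma'}$ are diffeomorphic
    if and only if~$\Gamma$ and~$\Gamma'$ are isomorphic, and
  \item $M_\Gamma$ is parallelisable if~$\Gamma$ has no edges,
    and not stably parallelisable otherwise.
  \end{enumerate}
  In particular, there is~$\varepsilon=\varepsilon(k)>0$
  such that for all large~$n$, some closed $k$-connected $n$-manifold
  carries at least~$2^{\varepsilon n}$ pairwise non-diffeomorphic
  homogeneous smooth structures.
\end{Theorem}

\begin{proof}
Choose~$j\ge2$ such that~$4j-1$ is prime and~$4j-2\ge k$.
Let~$p$ be a prime factor of~$2^{4j-1}-1$.
Then~$p$ divides~$\abs{bP_{8j}}$.
Moreover, $2$ has order~$4j-1$ modulo~$p$, so~$p>4j$.
Let~$X=X_{j,p}$, and let~$u=g^*u_0\in H^{4j}(X;\F_p)$.

Consider the map
	$$g_2\colon X\times X\to S^{4j}\times S^{4j}\to S^{4j}\wedge S^{4j}=S^{8j}\;.$$
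It pulls a generator of~$\K(S^{8j})$ back to~$g^*\beta\times g^*\beta$.
By Proposition~\ref{SphereProp}, the homogeneous class
	$$v=(2j-1)!\;g^*\beta\times g^*\beta\quad\in\K(X\times X)$$
satisfies~$pv=0$.
Therefore~$\psi^2v=2^{4j}v=2v$, and we put
	$$\delta=r(\psi^2v-v)=rv\;.$$
This class is pulled back from~$S^{8j}$,
so its Pontryagin classes vanish below degree~$8j$.
Since~$c\delta=2v$, equation~\eqref{BottFormel} for~$S^{8j}$ gives
\begin{equation}\label{PontFormel}
  p_{2j}(\delta)=\lambda\,u\times u\quad\in H^{8j}(X\times X;\F_p)\;,
	\qquad\lambda=\pm2\,(2j-1)!\,(4j-1)!\;.
\end{equation}
Here~$\lambda\ne0$ in~$\F_p$ because~$p>4j$.
So~$\delta$ has order~$p$,
and it is PL trivial by Lemma~\ref{MilnorLemma} applied to~$g_2$.

Proposition~\ref{ChangeProp} gives fibre homotopy equivalent
Stiefel products~$A_0$ and~$A_1$ over~$X\times X$ with $8j$-connected fibres,
such that~$\tau(A_0)=0$ and~$\tau(A_1)=\delta$.
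For each ordered pair~$\mu\ne\nu$ of vertices,
let~$\pr_{\mu\nu}\colon X^t\to X\times X$ be the corresponding projection.
Pull back~$A_1$ by~$\pr_{\mu\nu}$ if~$\{\mu,\nu\}$ is an edge of~$\Gamma$,
and pull back~$A_0$ otherwise.
Let~$\pi\colon P_\Gamma\to X^t$ be the fibre product
of these~$t(t-1)$ bundles.
It is a Stiefel product over~$X^t$,
and hence a $(4j-2)$-connected homogeneous space.
Because~$[TX]=0$, we have
\begin{equation}\label{GraphTangent}
  [TP_\Gamma]=\pi^*\sum_{\{\mu,\nu\}\in\Gamma}
	\bigl(\pr_{\mu\nu}^*\delta+\pr_{\nu\mu}^*\delta\bigr)\;,
\end{equation}
where the sum runs over the edges.

All~$P_\Gamma$ are fibre homotopy equivalent,
and their stable tangent bundles are PL trivial.
Their common dimension~$d$ is at most~$C_0t^2$,
where~$C_0$ depends only on~$X$ and~$A_0$, and hence only on~$k$.
Put~$C=2C_0+1$.
For~$n\ge Ct^2$ we have~$n-d\ge d+2$, and we define
	$$M_\Gamma=P_\Gamma\times S^{n-d}\;.$$
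Now~(1) follows from Lemma~\ref{MazurLemma}.

The fibres of~$M_\Gamma\to X^t$ are $8j$-connected,
so both spaces have the same cohomology ring up to degree~$8j$.
By Proposition~\ref{SphereProp} and the K\"unneth formula,
the pullbacks~$u_1$, \dots, $u_t$ of~$u$ form a basis
of~$H^{4j}(M_\Gamma;\F_p)$.
We have~$u_\mu^2=0$,
and the products~$u_\mu u_\nu$ with~$\mu<\nu$ are linearly independent.
As~$p$ is odd, the elements of square zero in~$H^{4j}(M_\Gamma;\F_p)$
are exactly the multiples of the individual~$u_\mu$.
By~\eqref{PontFormel} and~\eqref{GraphTangent},
\begin{equation}\label{GraphPont}
  p_{2j}(M_\Gamma)=2\lambda\sum_{\{\mu,\nu\}\in\Gamma}u_\mu u_\nu
	\quad\in H^{8j}(M_\Gamma;\F_p)\;.
\end{equation}
A diffeomorphism~$M_\Gamma\to M_{\Gamma'}$ permutes the lines~$\F_p\,u_\mu$
and preserves~$p_{2j}$.
By~\eqref{GraphPont}, the permutation is an isomorphism of graphs.
Conversely, an isomorphism of graphs permutes the factors of~$X^t$
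and of the fibre product, and so induces a diffeomorphism.
This proves~(2),
and~(3) follows from~\eqref{GraphTangent} and~\eqref{GraphPont}.

For the last claim, take~$t=\bigl\lfloor\sqrt{n/C}\bigr\rfloor$.
There are at least~$2^{t(t-1)/2}/t!$ isomorphism classes of graphs
with~$t$ vertices.
\end{proof}

\begin{Remark}\label{FinalRemark}
  The proof of~(2) uses only the homotopy type and the stable tangent bundle.
  So non-isomorphic graphs give spaces that remain non-diffeomorphic
  after multiplication by any~$\R^s$,
  and after connected sum with any homotopy sphere.
  All spaces in this section satisfy~$\rk G-\rk H\ge2$,
  so the representation theoretic term in the formula of~\cite{G}
  vanishes for them.

  Our examples have very large dimensions and contain spheres as factors.
  We do not know whether Theorem~\ref{UnivTheorem} holds for classes
  of even order.
  Neither do we know whether there are highly connected homogeneous spaces
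  that are homeomorphic and both parallelisable, but not diffeomorphic.
\end{Remark}

\end{document}
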